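\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\vol}{vol}

\title{Taut foliations on homology 3-spheres with large linking numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper extends Gabai's existence theorem for taut foliations to hyperbolic rational homology 3-spheres that come close to having first Betti number one, with no bound on their volume. It follows that, for bounded Heegaard genus and injectivity radius bounded below, an isolated and localized small eigenvalue on coexact 1-forms forces a taut foliation. The L-space conjecture is deduced for new families of integral homology spheres.
\end{abstract}

\maketitle

\section{Introduction}

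I begin with some terminology. A rational homology 3-sphere $Y$ is an \emph{L-space} when $\widehat{HF}(Y)$ has rank $|H_1(Y;\Z)|$. The L-space conjecture \cite{BGW,Ju} predicts that for irreducible $Y$ three conditions are equivalent: $Y$ is not an L-space, $\pi_1(Y)$ is left-orderable, and $Y$ has a co-oriented taut foliation. The third implies the first \cite{OS,Bo,KR}. For a hyperbolic integral homology sphere it also implies the second, because the faithful circle action of \cite{CD} lifts to the line.

Gao \cite{Gao} found hyperbolic integral homology spheres that are not L-spaces and have no nontrivial $\widetilde{PSL_2(\R)}$ representation. So orders have to come from somewhere else, and it is natural to look for general reasons why a homology sphere should be foliated. When $b_1>0$ the reason is Gabai's theorem \cite{Ga}. Roberts \cite{Ro}, Li--Roberts \cite{LR}, Kalelkar--Roberts \cite{KaR} and Massoni--Zung \cite{MZ} foliate Dehn fillings near a filling with $b_1>0$. Their neighborhoods depend on the manifold being filled, and the fillings of one manifold have bounded volume. Here I treat sequences whose geometric limit has infinite volume.

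For a real 1-cycle $c$ in a Riemannian rational homology sphere $Y_n$, let $\|c\|_n$ be the least mass of a real 2-current bounded by $c$, and let $\lk_n$ be the rational linking number. If $Y_n$ converges geometrically to $Z$, I regard each compact subset of $Z$ as a subset of $Y_n$ for large $n$. All manifolds are oriented. The main result is:

\begin{theorem}\label{main}
Let $Y_n$ be hyperbolic rational homology 3-spheres with injectivity radius at least $\varepsilon>0$. Suppose that they converge geometrically to a manifold $Z$ with finitely generated fundamental group and only degenerate ends. Suppose there are numbers $N_n\to\infty$, a sign $\kappa$ and a nonzero class $u\in H^1(Z;\R)$ such that
\begin{itemize}
\item[(i)] $\lk_n(\gamma,\gamma')/N_n\to\kappa\,u(\gamma)u(\gamma')$ for all disjoint loops $\gamma,\gamma'$ in $Z$;
\item[(ii)] $\|c\|_n=O(N_n)$ for every real 1-cycle $c$ in $Z$, and $\|c\|_n=o(N_n)$ if $u(c)=0$.
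\end{itemize}
Then for all large $n$,
\begin{itemize}
\item[a)] $Y_n$ has a co-oriented taut foliation and is not an L-space;
\item[b)] $\pi_1(Y_n)$ is left-orderable if $Y_n$ is an integral homology sphere.
\end{itemize}
\end{theorem}

\noindent The hypotheses say that all Seifert surfaces of loops in $Z$, divided by $N_n$, approach multiples of a single cycle of finite area. No fibration or flow is assumed.

The first application is spectral. Let $\lambda_1\le\lambda_2\le\cdots$ be the eigenvalues of the Laplacian on coexact 1-forms. Lin and Lipnowski \cite{LL} proved that a hyperbolic rational homology sphere with $\lambda_1>2$ is an L-space. On the other hand $\lambda_1$ can be exponentially small in the volume \cite{Ru}; see also \cite{AAG}. The next theorem goes in the direction opposite to \cite{LL}.

\begin{theorem}\label{spectral}
Given $g,\varepsilon,C>0$ there is $\delta>0$ with the following property. Let $Y$ be a hyperbolic rational homology 3-sphere of Heegaard genus at most $g$ and injectivity radius at least $\varepsilon$, and let $\alpha$ be a coexact eigenform for $\lambda_1$. If
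\[
\|\alpha\|_{L^1}\le C\|\alpha\|_{L^\infty}\qquad\text{and}\qquad \vol(Y)\,\lambda_1\le\delta\lambda_2,
\]
then $Y$ has a co-oriented taut foliation and is not an L-space.
\end{theorem}

For the second application, let $V\cup_\Sigma W$ be any Heegaard splitting of genus at least 2 of any integral homology sphere. Then $H_1(\Sigma)=L_V\oplus L_W$, where the summands are spanned by the meridians of $V$ and of $W$. Write $p_V,p_W$ for the projections. Call a pseudo-Anosov map $\psi$ of $\Sigma$ \emph{admissible} if
\begin{itemize}
\item its repelling lamination is not a limit of meridians of $V$ or of $W$;
\item $\psi_*$ has a simple eigenvalue $\Lambda$ whose modulus exceeds that of all the others, and an eigenvector $e$ for $\Lambda^{-1}$ has intersection number $p_We\cdot e\neq0$.
\end{itemize}

\begin{theorem}\label{family}
Let $\psi$ be admissible and let $h$ be any element of the Torelli group that does not preserve the attracting lamination of $\psi$. Let $Y_n$ be the integral homology sphere obtained by attaching $V$ to $\Sigma$ by $\psi^n$ and $W$ by $h\psi^n$. Then for all large $n$, $Y_n$ is hyperbolic and satisfies all three conditions of the L-space conjecture.
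\end{theorem}

These results fall short of the conjecture, even for integral homology spheres of bounded genus. For instance, they say nothing about gluing by high powers of a Torelli map, where the linking numbers stay bounded.

Section 2 shows that a Seifert surface carrying tall enough stacks of parallel handles gives a taut foliation, even if it is not of minimal genus. Section 3 shows that Seifert surfaces of knots far out in $Z$ are nearly as efficient as those of any other knot. Section 4 finds stacks of handles on these surfaces and moves their boundary onto the stacks, which proves Theorem \ref{main}. Theorems \ref{spectral} and \ref{family} are deduced in Section 5.

\section{Foliations from stacks of handles}

Write $x(S)$ for the sum of $-\chi$ over the components of $S$ with $\chi<0$, and also write $x$ for the Thurston norm \cite{Th}.

Let $K$ be a homotopically nontrivial knot in a hyperbolic rational homology sphere $Y$. Its exterior $M$ is irreducible and has incompressible boundary, and every closed oriented surface in $M$ is null-homologous. Give $\partial M$ coordinates $(\theta,t)\in\R/\Z\times\R/F\Z$, where $F$ is a positive integer and the circles of constant $t$ are meridians.

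A \emph{screw of type $(b,H)$}, with $b\ge1$, is a properly embedded oriented surface $S\subset M$ without closed components, together with two disjoint products $B_i=T_i\times I_i\subset M$, such that:
\begin{itemize}
\item $\partial S$ is the oriented sum of the $F$ meridians $t\in\Z$ and $b$ copies of the longitude $\theta=1/4$, each family being coherently oriented;
\item $T_i$ is a one-holed torus and $I_i\subset\R/F\Z$ is an interval with integer endpoints;
\item $B_i\cap\partial M=a_i\times I_i$, where the arc $a_i\subset\partial T_i$ is identified with a short arc about $\theta=(i-1)/2$;
\item $S\cap B_i=T_i\times(I_i\cap\Z)$;
\item $I_1\cup I_2$ is the whole circle, and both components of $I_1\cap I_2$ have length at least $H$.
\end{itemize}

The next proof combines two known devices. One is to lower the genus through a sequence of successively disjoint surfaces \cite{ST,Ka}. The other is to use a handle to insert a commutator into the holonomy, as in \cite{EHN}.

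\begin{lemma}\label{screw}
If $S$ is a screw of type $(b,H)$ and $H>x(S)-x([S])+2b$, then $Y$ has a co-oriented taut foliation.
\end{lemma}

\begin{proof}
Cut $M$ along $S$ to get a sutured manifold $(X,\gamma)$. Here $R_\pm$ are copies of $S$, and $\gamma$ consists of the annuli of $\partial M-\partial S$. Since $S$ has no closed components, $X$ is irreducible. Each piece $T_i\times[k,k+1]$ is cut off from $X$ by the product disc $\overline{\partial T_i-a_i}\times[k,k+1]$.

Suppose that $(X,\gamma)$ is not taut. A compression of $S$ cannot create a disc, so it would lower $x$. Hence in any case the class $[R_+]=[R_-]\in H_2(X,\gamma)$ has a representative $S'$ with $x(S')<x(S)$. We may take $S'$ incompressible, with one core curve of each annulus of $\gamma$ as its boundary. After removing circles of intersection by isotopy, $S'$ meets each product disc in one arc, which we place at height $k+1/2$.

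Now $S'\cap(T_i\times[k,k+1])$ is bounded by $\partial T_i\times\{k+1/2\}$. This curve is essential in the piece, so the component that it bounds has positive genus. Replace the intersection by $T_i\times\{k+1/2\}$ and discard all closed components. This does not raise $x$ or change the class in $H_2(M,\partial M)$. After shifting $t$ by $1/2$, we have a screw of type $(b,H-1)$ with smaller $x$.

This step can be performed at most $x(S)-x([S])$ times. We may therefore assume that $(X,\gamma)$ is taut and $H>2b$.

Removing the product pieces leaves a taut sutured manifold $(X',\gamma')$ \cite[Lemma 3.12]{Ga}. By \cite[Theorems 4.2 and 5.1]{Ga} it has a co-oriented foliation that is tangent to $R(\gamma')$, is transverse to $\gamma'$, and has no Reeb annuli on $\gamma'$. Every leaf meets a closed transversal or a transverse arc with ends on $R(\gamma')$. Isotope the foliation to be transverse to the vertical intervals of $\gamma'$, extend it as a product over the removed pieces, and reglue along $S$. This gives a foliation of $M$.

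Let $P_1$ be its holonomy on $\partial M$ from $\theta=0$ to $\theta=1/2$, and $P_2$ the holonomy from $\theta=1/2$ to $\theta=1$. Every boundary leaf stays between consecutive curves of $\partial S$, so the natural lifts of $P_1$ and $P_2$ move points by at most $b+1\le 2b$.

Every orientation-preserving homeomorphism of an interval is a commutator. We may thus replace the product foliation of $B_i$ by a foliated interval bundle over $T_i$ with any holonomy around $\partial T_i$, and trivialize it over $\partial T_i-a_i$ so that it matches the old foliation. On $\partial M$ this inserts an arbitrary orientation-preserving homeomorphism $g_i$ supported in $I_i$. The total holonomy becomes $P_2g_2P_1g_1$.

Let $A$ be the closure of the complement of $I_2$. Because $H>2b$, both $P_2(A)$ and $P_1^{-1}(A)$ lie in the interior of $I_1$. Choose $g_1$ supported in $I_1$ and equal to $P_1^{-1}P_2^{-1}$ on $P_2(A)$. Then $g_2=(P_1g_1P_2)^{-1}$ is supported in $I_2$, and the lifted total holonomy is the identity. All boundary leaves are now meridians. Capping them with discs gives a co-oriented foliation of $Y$ transverse to $K$.

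Suppose that it has a compact leaf $G$. Then $G$ separates $Y$, so it misses every closed transversal, including $K$. Every leaf that meets $\partial M$, $B_1\cup B_2$ or $R(\gamma')$ also meets $K$. So all those leaves lie on one side of $G$, and $G$ is an interior leaf of $X'$. It must then meet a transverse arc with ends on $R(\gamma')$. Such an arc ends on opposite sides of $G$, a contradiction. With no compact leaf the foliation is taut. By \cite{Ca} it may be isotoped to have smooth leaves and a continuous tangent plane field.
\end{proof}

\section{Seifert surfaces with distant boundary}

In this section and the next, assume the hypotheses of Theorem \ref{main}. Part (b) follows from part (a). For (a) it is enough to find a foliated member of every subsequence, so I will pass to subsequences freely.

I will use the averaging argument behind the deformation theorem in the following form.

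\smallskip
\noindent$(*)$ \emph{In a manifold of bounded geometry, consider a graph whose edges have bounded length, with boundedly many meeting each unit ball. After a small ambient isotopy, it meets a given surface in at most a constant times the area of the surface in its unit neighborhood. For a real 2-current with boundary away from the graph, the mass bounds the sum of the absolute intersection numbers with the edges in the same way.}
\smallskip

\begin{lemma}\label{cocycle}
Let $\Gamma\subset Z$ be a link, and let $v_n\to v$ be real combinations of its components. On the exterior of $\Gamma$ in $Y_n$, the class $\lk_n(v_n,\cdot)/N_n$ has a simplicial representative of $\ell^1$-norm $O(1)$, and of norm $o(1)$ if $u(v)=0$. The same bounds hold for its Thurston norm. The triangulations may be taken to have bounded valence and to be independent of $n$ on any given compact polyhedron in $Z$.
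\end{lemma}

\begin{proof}
Use triangulations of uniformly bounded geometry that agree on a large compact part of $Z$. Apply $(*)$ to a current bounded by $v_n$, and use (ii). An integral cocycle $z$ is dual to a normal surface made of $O(\|z\|_1)$ discs, which bounds the Thurston norm.
\end{proof}

\begin{lemma}\label{far}
There are simple closed geodesics $K_j\subset Z$ of bounded length, leaving every compact set, with $u(K_j)\ne0$.
\end{lemma}

\begin{proof}
By tameness $Z$ is the interior of a compact manifold. If $u$ vanished on every end, it would be dual to a compact 2-cycle. This cycle bounds in $Y_n$, so it has zero intersection with every loop, and we would have $u=0$.

So $u$ is nonzero on some end. That end is degenerate and thick, so it is exited by surfaces of bounded diameter that carry its homology \cite{Can}. This gives loops of bounded length, arbitrarily far out, on which $u\neq0$. The geodesic representative of such a loop is a bounded distance away. If it is not simple, it splits into two loops, each shorter by at least $2\varepsilon$, and $u$ is nonzero on one of them. After boundedly many repetitions we reach a simple geodesic.
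\end{proof}

We may assume that the closed unit neighborhoods $U_j$ of the $K_j$ are disjoint. For a knot $K\subset Z$ with $u(K)\ne0$, define a class on its exterior in $Y_n$ by
\[
\phi^K_n=\frac{\lk_n(K,\cdot)}{N_n\,u(K)} .
\]
By (i), $\phi_n^K(\gamma)\to\kappa u(\gamma)$ for every loop $\gamma\subset Z-K$. There are countably many knots up to isotopy, so by Lemma \ref{cocycle} we may assume that all the limits
\[
\bar x(K)=\lim_n x(\phi^K_n)
\]
exist and are finite.

A \emph{minimizer for $K$} is a norm-minimizing surface, with coherently oriented boundary and no closed components, representing an integral class $\rho^{-1}\phi_n^K$ with $\rho>0$. It is incompressible and boundary-incompressible. I call $\rho$ its weight. From now on its area, its value of $x$ and its numbers of sheets are all multiplied by $\rho$. Evaluating on a meridian shows that $\rho\le 1/(N_n|u(K)|)\to0$.

\begin{lemma}\label{area}
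For each such $K$ there is a compact set $P_K\subset Z$ such that, for large $n$, some minimizer for $K$ has area at most $4\pi x(\phi_n^K)+1$ outside $P_K$. One can take $P_{K_j}=U_j$.
\end{lemma}

\begin{proof}
First I find a compact set $P_0\subset Z$, and a part of $P_0$ containing $K$ whose complement in $Y_n$ has a complete, negatively curved, cusped metric. This metric will agree with the hyperbolic metric outside $P_0$.

The curve $K_j$ is close to a simple closed geodesic of $Y_n$. In this case Kerckhoff's metric on the complement of the geodesic will do, with $P_0$ a thin tube (see \cite{Ag}).

For general $K$ I use the gluing method of \cite{NS1}. Every torus in $Z$ bounds a compact region. Remove from $Z$ a neighborhood of $K$ and the compact regions bounded by the JSJ tori of $Z-K$. The remainder $Z'$ is atoroidal and contains all the ends of $Z$. A curve in an end that compresses in $Z'$ also compresses in $Z$. So the ending laminations of $Z$ are filling laminations in the Masur domains for $Z'$. By the realization theorem \cite{NS2,Oh}, they are the ending laminations of a hyperbolic structure on $Z'$ whose tori are cusps.

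Degenerate ends with the same ending lamination have bi-Lipschitz neighborhoods \cite{BCM,Bw}. Going out an end, these maps subconverge to a bi-Lipschitz map between doubly degenerate manifolds, which is homotopic to an isometry \cite{Su}. So corresponding ends of $Z$ and $Z'$ contain wide product regions that are as close to isometric as we like. Interpolate across these regions between the metric of $Z'$ and that of $Y_n$. For large $n$ the result is negatively curved, as required.

Now take a minimizer, and make it meet the bounding tori in essential curves. Straighten an ideal triangulation of its part in the negatively curved region, pushing annuli into the cusps. By Gauss--Bonnet we get a properly homotopic map with area at most $4\pi x(\phi_n^K)$ outside $P_0$.

Let $P_K$ be a slightly larger compact set. Choose a metric on the exterior of $K$ that is a product near the boundary, is at most the hyperbolic metric outside $P_0$, and equals it outside $P_K$. Make it so small on $P_0$ that our map has area at most $1$ there. By \cite{FHS}, least area representatives of the components of an embedded two-sided incompressible surface become disjointly embedded after an arbitrarily small perturbation. They form the required minimizer.
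\end{proof}

Put $E=\limsup_j\bar x(K_j)$.

\begin{lemma}\label{compare}
Every knot $K\subset Z$ with $u(K)\neq0$ satisfies $\bar x(K)\ge E+|u(K)|$. In particular $E$ is finite.
\end{lemma}

\begin{proof}
Take the minimizers for $K$ given by Lemma \ref{area}. After passing to a subsequence, their areas in $U_j$ converge to numbers $A_j$, for all $j$ with $U_j\cap P_K=\emptyset$. The sum of the $A_j$ is finite, so $A_j\to0$.

Let $x'$ be the Thurston norm of the exterior of $K\cup K_j$. By $(*)$, and then by Lemma \ref{cocycle} applied to $K/u(K)-K_j/u(K_j)$,
\[
x'(\phi_n^{K_j})\le x'(\phi_n^K)+o(1)\le\bar x(K)+C A_j+o(1),
\]
where $C$ is independent of $j$.

A surface realizing the left side, with coherent boundary, has $|\phi_n^{K_j}(K)|=|u(K)|+o(1)$ meridians of $K$ in its boundary. Cap them with discs. No sphere results, since a sphere has zero intersection number with $K$. No disc results, since the exterior of $K_j$ has incompressible boundary. So each cap lowers $x$, and
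\[
\bar x(K_j)\le\bar x(K)-|u(K)|+CA_j.
\]
Let $j\to\infty$.
\end{proof}

\section{Handles in the limit}

I will prove Theorem \ref{main} in this section.

Fix a triangulation of $Z$ of bounded geometry, and finite subcomplexes $Q_j$ exhausting $Z$ whose unit neighborhoods miss $U_j$. Let $S_{j,n}$ be a minimizer for $K_j$ from Lemma \ref{area}. By $(*)$ we may assume that its total intersection with the edges of $Q_j$ is bounded, independently of $j$, for large $n$. Extend the triangulation of $Q_j$ over the exterior of $K_j$ in $Y_n$ and isotope $S_{j,n}$ to be normal. This adds no intersections with edges of $Q_j$.

Along subsequences, let first $n\to\infty$ and then $j\to\infty$. The weighted normal coordinates converge to numbers $w(D)$, one for each normal disc type $D$, with $\sum_D w(D)<\infty$. Below, \emph{eventually} means for all large $j$ and then for all large $n$.

These numbers describe a measured lamination in the usual way \cite{MS}. Let $J$ be the disjoint union of intervals $J_D$ of length $w(D)$. The matching equations give isometries between subintervals of $J$. Taking a disc of type $D$ for each point of $J_D$ and gluing by these isometries gives surfaces, the \emph{leaves}. They lie in the fibered neighborhood of a branched surface $\mathcal B\subset Z$.

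Discard the countably many leaves that meet an endpoint of one of the subintervals or have a reflection in their holonomy. A compact connected subsurface $T$ of any remaining leaf is a level of an embedded product $T\times I$ whose levels lie in leaves.

Almost every noncompact leaf is \emph{recurrent}: it meets every neighborhood in $J$ of each of its points infinitely often. Indeed, if a set of positive measure were met only finitely often by infinite leaves, then $J$ would have infinite measure.

\begin{lemma}\label{genus}
Some recurrent leaf contains a one-holed torus.
\end{lemma}

\begin{proof}
Orient each disc type. The orientations of the sheets of $S_{j,n}$ define functions with values $\pm1$. After passing to subsequences these have a weak limit $\sigma\colon J\to[-1,1]$. The gluing maps converge, so $\sigma$ times the orientation of the discs is constant along almost every leaf.

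Take a loop $\gamma$ with $u(\gamma)\ne0$, and a compactly supported closed 2-form $\omega$ dual to it. Collapse the normal discs onto $\mathcal B$. Since $\phi_n^{K_j}(\gamma)\to\kappa u(\gamma)$,
\begin{equation}\label{flux}
\sum_D\Big(\int_D\omega\Big)\Big(\int_{J_D}\sigma\Big)=\pm u(\gamma)\neq0 .
\end{equation}
Compact leaves bound in $Y_n$, so they contribute nothing to this sum.

Suppose that almost every noncompact leaf is planar. Place the intervals $J_D$ disjointly in $\R$. Lying in the same leaf is then a subrelation of the orbit relation of a countable group of isometries of $\R$. This group is amenable, so the relation is hyperfinite \cite{CFW}. Thus for any $\eta>0$ we can cut the noncompact leaves into finite pieces along a set of normal arcs of measure less than $\eta$.

A planar piece with $k$ boundary arcs has a triangulation with $O(k)$ triangles and all vertices on its boundary. Straightening it in $Z$ shows that the integral of $\omega$ over the piece is $O(k)$. So the left side of \eqref{flux} is $O(\eta)$ for every $\eta$, a contradiction.
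\end{proof}

\begin{lemma}\label{stacks}
There are $\delta>0$, a knot $K\subset Z$ with $u(K)\neq0$, and disjoint products $B_i=T_i\times I_i$ attached to a tubular neighborhood $\nu K$ as in Section 2, such that:
\begin{itemize}
\item[1)] every loop in $B_i$ is rationally null-homologous in $Z-K$;
\item[2)] eventually, after an isotopy, $S_{j,n}$ meets $\nu K$ in coherently oriented meridian discs and meets each $B_i$ in levels;
\item[3)] each component of $I_1\cap I_2$ then contains sheets of total weight at least $\delta$.
\end{itemize}
\end{lemma}

\begin{proof}
An integral cohomology class on a one-holed surface of genus $m$ is dual to a multiple of a nonseparating simple closed curve. So it vanishes on a one-holed subsurface of genus $m-1$. I will use this twice.

Take the leaf $\mathcal L$ of Lemma \ref{genus}, a one-holed torus $T_0\subset\mathcal L$ and a product $T_0\times I_0$. By recurrence $\mathcal L$ contains $m=b_1(Z)+5$ levels of this product. Join them by bands to get a one-holed subsurface $T^*\subset\mathcal L$ of genus $m$.

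Following a loop of $T^*$ in $S_{j,n}$ may shift the sheets by a small amount. This defines a homomorphism $H_1(T^*)\to\R$ depending on $j$ and $n$. The $m$ handles run through the same disc types and gluing maps, so they have the same shifts up to fixed signs. All these homomorphisms therefore factor through one map $H_1(T^*)\to H_1(T_0)=\Z^2$. Choose a one-holed subsurface $T\subset T^*$ of genus $m-2$ on which this map vanishes, and a thin product $T\times I$. Eventually, after an isotopy, $S_{j,n}$ meets $T\times I$ in levels, and their weighted distribution tends to Lebesgue measure on $I$.

These levels are coherently oriented. Otherwise we could remove two adjacent, oppositely oriented copies of $T$ and insert the annulus between their boundaries. This would preserve the class and lower $x$.

By recurrence there is an embedded arc in $\mathcal L$, with interior outside $T\times I$, from $\partial T\times\{s\}$ to $\partial T\times\{s'\}$ with $s<s'$. Choosing $I$ generically ensures that $s,s'$ are interior points. Thicken the arc to a band $R$, and then to a product $R\times[-3\delta,3\delta]$ with $\delta$ small. The sheets of $S_{j,n}$ eventually run along it. By coherence, its level $\tau$ joins the level $s+\tau$ to the level $s'+\tau$.

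Now define a closed transversal $K$. It rises through the center of $R$ for $|\tau|\le2\delta$. For $2\delta\le\tau\le3\delta$ it moves along the first half of $R$ into a collar of $\partial T$. It rises vertically in this collar from height $s+3\delta$ to height $s'-3\delta$. Finally, for $-3\delta\le\tau\le-2\delta$, it moves along the collar and the second half of $R$ back to the center. Eventually $S_{j,n}$ crosses $K$ coherently with total weight close to $s'-s$. So $u(K)\neq0$.

The group $H^1(Z-K;\Z)$ has rank at most $b_1(Z)+1$. So the complement of the collar in $T$ contains two disjoint one-holed tori on which all these classes vanish. Let $s''=(s+s')/2$. At each height in $[s-\delta,s''+\delta]$, join the first torus to $\partial\nu K$ by a band in that level, running into the first half of $R$ when $K$ does. These surfaces sweep out $B_1$. Build $B_2$ in the same way from the second torus, the heights $[s''-\delta,s'+\delta]$ and the second half of $R$.

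The two products can be taken disjoint. Their heights overlap along $K$ in two intervals of length $2\delta$. Choose coordinates on $\partial\nu K$ in which they are attached at $\theta=0$ and $\theta=1/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $K,B_1,B_2,\delta$ from Lemma \ref{stacks}. Fix $j$ so large that the lemma applies, that $\bar x(K_j)<E+\delta/2$, and that the loops of $B_i$ are rationally null-homologous in $Z-(K\cup K_j)$. Write $S=S_{j,n}$. The plan is to move the boundary of $S$ from $K_j$ to $K$ by adding a surface of negligible size.

Let $\ell$ be the longitude $\theta=1/4$ of $K$. On the exterior of $K\cup K_j$ put
\[
\xi=r_n\phi_n^K-\phi_n^{K_j},\qquad r_n=\phi_n^{K_j}(\ell)/\phi_n^K(\ell)\longrightarrow1 .
\]
The class $\xi$ vanishes on $\ell$ and on $B_1\cup B_2$. Its value on the meridian of $K$ has absolute value $b=O(1/N_n)$, and $b\ne0$. It is the weight of $S$ times a rational class.

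By Lemma \ref{cocycle}, $\xi$ has a cocycle of norm $o(1)$. Change this cocycle by a coboundary so that it vanishes on $B_1\cup B_2$ and is dual on $\partial\nu K$ to a multiple of $\ell$. These conditions concern a fixed finite complex, so the norm is still $o(1)$. Replace $S$ by parallel copies of proportionally smaller weight. Then $\xi$ is represented by a surface $G$ of the same weight, with $x(G)=o(1)$, which misses $B_1\cup B_2$ and meets $\partial\nu K$ in parallel copies of $\ell$ of total weight $b$.

Let $S^\circ$ be the part of $S$ outside $\nu K$. Then
\[
x(S^\circ)=\bar x(K_j)+|u(K)|+o(1).
\]
It is incompressible, because $S$ is incompressible and all its punctures have the same sign.

Prepare $S^\circ$ and $G$ for an oriented sum as in \cite{Th}. First arrange that their boundaries cross with constant sign on each torus, so that no arc of intersection is inessential. Then surger $G$ along innermost discs of $S^\circ$ and discard spheres. These discs miss $B_1\cup B_2$, because each level of $B_i$ is connected, misses $G$ and meets $\partial\nu K$. All remaining curves of intersection are essential in both surfaces. So the oriented sum has $x$ at most $x(S^\circ)+x(G)$.

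The sum represents $r_n\phi_n^K$, which vanishes on the meridian of $K_j$. Cap its boundary inside $\nu K_j$ with discs and annuli, and discard closed components. After trimming the $B_i$ to their outermost sheets, we have a screw $S'$ for $K$ whose overlaps have weighted length at least $\delta-o(1)$. By Lemma \ref{compare},
\begin{align*}
x(S')-x([S'])&\le\bar x(K_j)+|u(K)|-\bar x(K)+o(1)\\
&\le\bar x(K_j)-E+o(1)<\delta/2+o(1).
\end{align*}
Since $b\to0$, dividing by the weight gives the inequality of Lemma \ref{screw} for large $n$. So $Y_n$ has a co-oriented taut foliation.
\end{proof}

\section{Small eigenvalues and Heegaard splittings}

\begin{proof}[Proof of Theorem \ref{spectral}]
Suppose that $Y_n$ are counterexamples with $\vol(Y_n)\lambda_1/\lambda_2\to0$. Test forms supported in an embedded ball bound $\lambda_2$ from above, so $\lambda_1\to0$. For large $n$ the eigenvalue $\lambda_1$ is simple. Its eigenform therefore satisfies $*d\alpha_n=\kappa\sqrt{\lambda_1}\,\alpha_n$, and we may assume that the sign $\kappa$ is constant. Put $N_n=\lambda_1^{-1/2}$.

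Normalize $\|\alpha_n\|_{L^2}=1$. Elliptic estimates bound $\|\alpha_n\|_{L^\infty}$ from above, so $\|\alpha_n\|_{L^1}$ is bounded. Also $1\le\|\alpha_n\|_{L^1}\|\alpha_n\|_{L^\infty}\le C\|\alpha_n\|_{L^\infty}^2$.

Base $Y_n$ at a maximum of $|\alpha_n|$ and take a geometric limit $Z$. By Biringer--Souto \cite{BS}, thick closed hyperbolic 3-manifolds of bounded rank consist of boundedly many pieces of bounded diameter joined by product regions of bounded genus. So $\pi_1(Z)$ is finitely generated and all ends of $Z$ are degenerate.

The $\alpha_n$ subconverge to a nonzero closed and coclosed $L^2$ form on $Z$. Let $u$ be its class. The manifold $Z$ has at most linear volume growth, so its harmonic functions of finite energy are constant. Hence $u\neq0$.

For a real 1-cycle $c$ in $Z$, fix a dual closed 2-form $\omega_c$ supported near $c$. Its coexact primitive in $Y_n$ is
\[
\beta_c=\kappa N_n\Big(\int\alpha_n\wedge\omega_c\Big)\alpha_n+\beta'_c,\qquad\|\beta'_c\|_{L^2}=O(\lambda_2^{-1/2}).
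\]
The integral tends to $u(c)$. Both $\|\beta_c'\|_{L^2}$ and $\|\beta'_c\|_{L^1}\le\vol(Y_n)^{1/2}\|\beta'_c\|_{L^2}$ are $o(N_n)$. Since $\lk_n(\gamma,\gamma')=\int\beta_\gamma\wedge\omega_{\gamma'}$ and $\|c\|_n\le\|\beta_c\|_{L^1}+O(1)$, conditions (i) and (ii) hold. Theorem \ref{main} gives a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{family}]
Write $A=\psi_*$. The meridians of the two handlebodies span $A^nL_V$ and $A^nL_W$. These are complementary, so $Y_n$ is an integral homology sphere.

Fix a marking $\mu$ of $\Sigma$. Because $h$ moves the attracting lamination of $\psi$, the sequences
\[
\psi^n\mu,\ \dots,\ \psi\mu,\ \mu,\ h\mu,\ h\psi\mu,\ \dots,\ h\psi^n\mu
\]
are uniform quasigeodesics in the curve complex with uniformly bounded subsurface projections. The condition on the repelling lamination makes them leave the two disc sets within a bounded distance of their endpoints. Thus the gluings have bounded combinatorics and large height in the sense of \cite{BMNS}.

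By the main theorem of that paper, $Y_n$ is hyperbolic for large $n$ and uniformly bi-Lipschitz to a model. The model consists of $V$, then $n$ copies of a fixed mapping cylinder of $\psi$, a cylinder for $h$, another $n$ copies in the opposite direction, and $W$. So the injectivity radii are bounded below, and a geometric limit based in the middle is a doubly degenerate manifold $Z\cong\Sigma\times\R$.

Define $u\in H^1(\Sigma;\R)$ by $A^{-n}c=\Lambda^n(u(c)e+o(1))$. Decompose a class $c$ as
\[
c=c_V+c_W,\qquad c_V=A^np_VA^{-n}c,\qquad c_W=A^np_WA^{-n}c .
\]
Fill $c_V$ by carrying it through the cylinders into $V$. In the $k$-th cylinder from the middle it has size comparable to $|A^{n-k}p_VA^{-n}c|$. Treat $c_W$ likewise. Summing over $k$ gives
\[
\|c\|_n=O\big(|\Lambda|^n\,|A^{-n}c|+1\big).
\]
This is $O(\Lambda^{2n})$, and it is $o(\Lambda^{2n})$ when $u(c)=0$. The same filling shows, with a fixed sign, that
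\[
\lk_n(c,c')=\pm\,c_W\cdot c'+O(1)=\pm\Lambda^{2n}\big(u(c)u(c')\,(p_We\cdot e)+o(1)\big).
\]
So (i) and (ii) hold with $N_n=\Lambda^{2n}|p_We\cdot e|$, and Theorem \ref{main} applies.
\end{proof}

\begin{remark}
Admissible maps exist for every splitting of genus at least 2. The quadratic form $p_We\cdot e$ is not identically zero and $Sp(2g,\Z)$ is Zariski dense. So any pseudo-Anosov map with a simple dominant eigenvalue has a conjugate satisfying the second condition. The limits of meridians are nowhere dense in $\mathcal{PML}(\Sigma)$ \cite{Ma}, and the Torelli group acts minimally there. A further conjugation by a Torelli element therefore gives the first condition.
\end{remark}

\end{document}
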